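\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\title{Reciprocity and equidistribution for Milnor invariants of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

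\begin{abstract}
We prove a reciprocity law for multiple quadratic residue symbols of every
length. From length four on it differs from the expected cyclic symmetry.
We also show, unconditionally, that the symbols of distinct primes are
equidistributed subject to this law and the shuffle relations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article determines how Morishita's multiple residue symbols
\cite{Mo02,Mo04} change when their arguments are rotated, and how they are
distributed. These symbols continue the sequence which begins with the
Legendre symbol and R\'edei's triple symbol \cite{Re39}. They are modelled
on Milnor's invariants of links \cite{Mi57}, which satisfy two families of
identities: the shuffle relations and cyclic symmetry. Morishita proved the
shuffle relations for primes. Cyclic symmetry is quadratic reciprocity in
length two and R\'edei's reciprocity law in length three. Amano, who
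constructed the symbol of length four, expected it to hold there too, and
left this open \cite[Remark 3.2.7]{Am14}.

We show that cyclic symmetry fails in every length at least four. The
correct law has an additional term, which comes from the square of complex
conjugation. For distinct primes we then show that nothing further
constrains the symbols.

\medskip
{\bf Milnor invariants of primes. }
We begin with the definition; details are in \S\ref{sec:setup}. Fix a prime
$\ell$, and let $S=(p_1,\dots,p_n)$ be distinct primes congruent to $1$
modulo $\ell$. Let $G_S$ be the Galois group of the maximal pro-$\ell$
extension of $\Q$ unramified outside $S$ and $\infty$. A \emph{marking} of
$S$ is a choice of an inertia generator $\tau_i$ and a Frobenius element
$\sigma_i$ at a place over each $p_i$, and of a complex conjugation
$\sigma_\infty$.

The free pro-$\ell$ group $F$ on $x_1,\dots,x_n$ maps onto $G_S$ by
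$x_i\mapsto\tau_i$. Choose lifts $y_i\in F$ of $\sigma_i$ and $c\in F$ of
$\sigma_\infty$. The Magnus expansion $x_i\mapsto 1+X_i$ embeds $F$ in the
ring of noncommutative power series over $\F_\ell$. For a word
$J=j_1\cdots j_s$ we write $f(J)$ for the coefficient of
$X_{j_1}\cdots X_{j_s}$ in $f$. The \emph{Milnor numbers} of $S$ are
$$
   \mu(i_1\cdots i_k):=y_{i_k}(i_1\cdots i_{k-1}),\qquad k\geq2.
$$
We call $S$ \emph{almost unlinked} if $\mu(J)=0$ for all words $J$ of length
less than $n$ without repeated letters. If moreover $\ell=2$, then the
\emph{multiple residue symbol}
$$
   [p_1,\dots,p_n]:=(-1)^{\mu(12\cdots n)}
$$
does not depend on any choices. For primes congruent to $1$ modulo $4$ and
$n=2,3,4$, it is the symbol of Legendre, R\'edei and Amano, respectively
\cite{Mo02,Am14}.

\medskip
{\bf The reciprocity law. }
For $I=i_1\cdots i_k$ put $I^+:=i_2\cdots i_ki_1$. A \emph{segment} of $I$
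is a subword made of consecutive letters. In \S\ref{sec:law} we prove

\begin{thm}\label{thm:law}
Let $\ell=2$, and let $I=i_1\cdots i_k$ be a word with $k\geq2$. Assume that
\begin{enumerate}[\rm(a)]
\item $\mu(J)=\mu(J^+)=0$ for every proper segment $J$ of $I$ of length at
least two;
\item no letter $j$ occurs $2^{e_j}$ times in succession, where $2^{e_j}$ is
the exact power of $2$ dividing $p_j-1$.
\end{enumerate}
Then
\begin{equation}\label{eq:law}
   \mu(i_1\cdots i_k)+\mu(i_2\cdots i_ki_1)
   =\sum_{t=1}^{k-1}c(i_1\cdots i_t)\,c(i_{t+1}\cdots i_k).
\end{equation}
\end{thm}

Condition (a) holds whenever Morishita's indeterminacy ideal of $I$ vanishes.
Condition (b) is automatic for words without repeated letters. We have
$c(i)\equiv(p_i-1)/2$, so for $k=2$ the theorem is quadratic reciprocity. If
all $p_i\equiv1\pmod4$, the right hand side vanishes for $k\leq3$. For $k=4$
it can be expressed by rational quartic residue symbols. Call a pair of
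primes $p\equiv q\equiv1\pmod 4$ with $(p/q)=1$ \emph{imaginary} if
$(p/q)_4(q/p)_4=-1$.

\begin{cor}\label{cor:four}
Let $p_1,\dots,p_4\equiv1\pmod4$ be distinct primes whose Legendre and
R\'edei symbols are all $1$. Then
$$
   [p_1,p_2,p_3,p_4]=-[p_2,p_3,p_4,p_1]
$$
if and only if both $\{p_1,p_2\}$ and $\{p_3,p_4\}$ are imaginary. This
happens for $(p_1,p_2,p_3,p_4)=(5,61,149,1669)$.
\end{cor}

\begin{rem}
Reciprocity laws of R\'edei type are usually derived from a product formula
for local invariants, see e.g.~\cite{St22}, and so is ours. The closest
earlier result is the higher R\'edei reciprocity law of Koymans and Pagano
\cite{KP20}. It exchanges two characters in extensions with group
$\F_2[V]\rtimes V$, where $V$ is elementary abelian and $\infty$ splits in
the $V$-extension. Milnor invariants of arbitrary length require the full
unitriangular groups.
\end{rem}

{\bf Equidistribution. }
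To formulate the converse of the reciprocity law we use quotients of
Milnor's reduced free group \cite{Mi54}.

\begin{defn}\label{def:reduced}
A finite $\ell$-group $\Gamma$ with generators $g_1,\dots,g_n$ of order
$\ell$ is \emph{reduced} if, for each $i$, the normal closure $N_i$ of $g_i$
is abelian and some endomorphism of $\Gamma$ kills $g_i$ and fixes the other
generators.

A \emph{datum} $d=(h_1,\dots,h_n;\gamma)$ consists of cosets
$h_i\in\Gamma/N_i$ whose elements commute with $g_i$, and an element
$\gamma\in\Gamma$ with $\gamma^2=1$.
\end{defn}

The unitriangular group of size $n+1$ over $\F_\ell$, with its standard
generators, is reduced. So is the group generated by the $1+X_i$ in any
quotient of $\F_\ell\la X_1,\dots,X_n\ra$ by monomials of length at least
two, provided these include all monomials with a repeated letter.

Let $B(\Gamma)\subset H^2(\Gamma,\{\pm1\})$ be the group of central
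extensions in which the preimage of every $N_i$ is abelian. We call $d$
\emph{admissible} if
\begin{equation}\label{eq:adm}
   \wt\gamma^{\,2}\prod_{i=1}^n[\wt g_i,\wt h_i]=1
   \qquad\text{in every }E\in B(\Gamma),
\end{equation}
where tildes denote arbitrary lifts to $E$. For odd $\ell$ we have
$B(\Gamma)=0$, and every datum is admissible.

Let $\PP$ be the set of primes congruent to $1$ modulo $\ell$ if $\ell$ is
odd, and modulo $4$ if $\ell=2$. Averages and densities over $\PP^n$ are
taken over tuples of distinct primes of $\PP$ up to $X$, as $X\to\infty$.
For $S\in\PP^n$, let $P_S(d)$ be the probability, for a random marking, that
there is a homomorphism $\rho:G_S\to\Gamma$ with
$$
   \rho(\tau_i)=g_i,\qquad\rho(\sigma_i)\in h_i,\qquad
   \rho(\sigma_\infty)=\gamma.
$$
The following result, proved in \S\ref{sec:equi}, takes up most of the paper.

\begin{thm}\label{thm:equi}
Let $d$ be a datum in a reduced $\ell$-group $\Gamma$. If $d$ is not
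admissible, then $P_S(d)=0$ for all $S\in\PP^n$. If $d$ is admissible, then
the average of $P_S(d)$ over $\PP^n$ exists and equals
$$
   \kappa(\Gamma):=\frac{|B(\Gamma)|}
   {|\Hom(\Gamma,\{\pm1\})|\ \prod_{i=1}^n|\Gamma/N_i|}.
$$
\end{thm}

For odd $\ell$ this says that, as far as reduced groups can detect, the $y_i$
behave like independent uniformly random elements of $F$. This is in the
spirit of the heuristics of Boston and Ellenberg \cite{BE11}. Condition
\eqref{eq:adm} is of the same nature as the lifting invariant in \cite{Wo21},
and the factor $|B(\Gamma)|$ is analogous to the Brauer group factor in the
conjectures of Loughran and Santens \cite{LS24}.

\medskip
{\bf Brunnian primes. }
In \S\ref{sec:brunnian} we apply Theorem~\ref{thm:equi} to multiple residue
symbols. For an almost unlinked $n$-tuple, call the $(n-2)!$ numbers
$\mu(I)$, where $I$ is an ordering of $1,\dots,n$ ending in $n-1,n$, the
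\emph{basic symbols}.

\begin{thm}\label{thm:brunnian}
Let $\ell=2$ and $n\geq2$.
\begin{enumerate}[\rm(a)]
\item The almost unlinked tuples whose basic symbols take prescribed values
have a density $\delta_n>0$ in $\PP^n$, independent of these values. It is
given by \eqref{eq:delta}; in particular
$$
   \delta_3=2^{-4},\qquad\delta_4=2^{-12},\qquad\delta_5=19\cdot2^{-44}.
$$
\item For every $n\geq4$, a positive proportion of almost unlinked tuples
satisfy $[p_1,\dots,p_n]=-[p_2,\dots,p_n,p_1]$. For $n=4$ this proportion is
$1/4$, and cyclic symmetry holds for all orderings of the four primes with
probability $27/64$.
\end{enumerate}
\end{thm}

Thus for every $n$ there are arithmetic analogues of Brunnian links, that
is, almost unlinked $n$-tuples with a nontrivial symbol. For $n=3$, part (a)
says that Borromean triples have density $1/128$ among all triples of
primes. Ishida, Kuramoto and Zheng \cite{IKZ24} proved this under the
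generalized Riemann hypothesis. Unconditional equidistribution results for
R\'edei symbols follow from the trilinear large sieve of Koymans and Smith
\cite{KS24}; see \cite{CKR25}. We know of no earlier density result for
Morishita's symbols of length $n\geq4$.

\begin{rem}
Theorem~\ref{thm:law} allows repeated letters, but Theorems~\ref{thm:equi}
and~\ref{thm:brunnian} concern only invariants with distinct letters. We
make no claim about the distribution of the others.
\end{rem}

\section{Markings and central extensions}\label{sec:setup}

Here we fix conventions and record the form of Hilbert reciprocity that we
need. We write $[a,b]=aba^{-1}b^{-1}$ and $G_k$ for the absolute Galois group
of a field $k$. All homomorphisms and cocycles are continuous.

\medskip
{\bf Markings. }
For each place $v$ of $\Q$ fix a decomposition group $D_v\subset G_\Q$. For a
prime $p\equiv1\pmod\ell$, let $T_p$ be the set of pairs $(\tau,\sigma)$ in
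$D_p$ such that $\tau$ lies in the inertia group and generates its maximal
pro-$\ell$ quotient, and $\sigma$ lifts the Frobenius automorphism. For every
such pair, the maximal pro-$\ell$ quotient of $D_p$ has the presentation
\begin{equation}\label{eq:local}
   \la\tau,\sigma\mid\tau^{p-1}[\tau,\sigma]\ra.
\end{equation}
In a marking of $S$, each $(\tau_i,\sigma_i)$ is a conjugate of a pair in
$T_{p_i}$, and $\sigma_\infty$ is a conjugate of the generator of $D_\infty$.
In a \emph{random} marking, the pairs and the conjugating elements are chosen
independently according to Haar measure.

By Koch's theorem (\cite{Ko02}; see also \cite[Chapter 7]{Mo12}), for any
marking and any lifts $y_i$, the map $F\to G_S$ is surjective and its kernel
is the closed normal subgroup generated by
\begin{equation}\label{eq:koch}
   r_i:=x_i^{p_i-1}[x_i,y_i],\qquad i=1,\dots,n.
\end{equation}

{\bf Local invariants. }
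Let $E$ be a central extension of a finite $2$-group $\Gamma$ by $\{\pm1\}$.
A homomorphism $f:D_v\to\Gamma$ gives a class
$f^*E\in H^2(\Q_v,\{\pm1\})\cong\{\pm1\}$. We write $\wt s$ for any lift of
$f(s)$ to $E$.

\begin{lem}\label{lem:hilbert}
Let $\ell=2$. The class $f^*E$ equals $1$ if $v$ is finite and $f$ is
unramified. It equals $\wt\tau^{\,p-1}[\wt\tau,\wt\sigma]$ if $v=p$ is odd and
$(\tau,\sigma)\in T_p$, and it equals $\wt\sigma_\infty^{\,2}$ if $v=\infty$.
Consequently, for every $\rho:G_S\to\Gamma$ and every marking,
$$
   \wt\sigma_\infty^{\,2}\prod_{i=1}^n
   \wt\tau_i^{\,p_i-1}[\wt\tau_i,\wt\sigma_i]=1.
$$
\end{lem}

\begin{proof}
The class is trivial exactly when $f$ lifts to $E$. An unramified $f$ always
lifts. In the other two cases the stated sign does not depend on the chosen
lifts. It is trivial exactly when $f$ lifts, by \eqref{eq:local} and because
$D_\infty\cong\Z/2$. The signs are invariant under conjugation. The last
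formula says that the local invariants of $\rho^*E\in\mathrm{Br}(\Q)[2]$ have
product $1$.
\end{proof}

\section{The reciprocity law}\label{sec:law}

In this section $\ell=2$. We apply Lemma~\ref{lem:hilbert} to the
unitriangular representation attached to a word (cf.~\cite{Dw75,Mo04}), and
then work out the case of four primes.

\begin{proof}[Proof of Theorem~\ref{thm:law}]
For a power series $f$, let $\theta(f)$ be the upper triangular matrix of
size $k+1$ with entries
$$
   \theta(f)_{ab}=f(i_a\cdots i_{b-1}),\qquad1\leq a\leq b\leq k+1.
$$
The map $\theta$ is an algebra homomorphism, and it sends $F$ into the
unitriangular group $U$. Let $Z\cong\F_2$ be the centre of $U$, given by the
upper right entry.

Condition (b) gives $\theta(X_j)^{2^{e_j}}=0$, so
$\theta(x_j)^{p_j-1}=1$. Hence
$$
   \theta(r_j)-1=\theta(X_jy_j+y_jX_j)\,\theta(y_jx_j)^{-1}.
$$
The series $X_jy_j+y_jX_j$ has no terms of degree less than two. Its
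coefficient at a word $J=j_1\cdots j_s$ with $s\geq2$ is
$$
   \delta_{j,j_1}\,\mu(J^+)+\delta_{j,j_s}\,\mu(J).
$$
By (a), only the upper right entry of $\theta(X_jy_j+y_jX_j)$ can be nonzero.
Such a matrix is unchanged on multiplication by an element of $U$. Therefore
$\theta(r_j)$ lies in $Z$, and its upper right entry is
$\delta_{j,i_1}\mu(I^+)+\delta_{j,i_k}\mu(I)$.

By \eqref{eq:koch}, $\theta$ induces a homomorphism $G_S\to U/Z$. We apply
Lemma~\ref{lem:hilbert} to the extension $U\to U/Z$, with the lifts
$\theta(x_j)$, $\theta(y_j)$ and $\theta(c)$. This gives
$$
   \mu(I^+)+\mu(I)+c^2(I)=0.
$$
Finally $c^2(I)=\sum_{t=0}^kc(i_1\cdots i_t)\,c(i_{t+1}\cdots i_k)$, and the
terms $t=0$ and $t=k$ cancel.
\end{proof}

{\bf Four primes. }
We recall some facts on R\'edei's fields from \cite[\S1]{Am14}. Let
$p\equiv q\equiv1\pmod4$ be distinct primes with $(p/q)=1$. There is a unique
dihedral field $K_{p,q}$ of degree $8$ in which exactly $p$ and $q$ ramify,
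both with index $2$. If $x^2=py^2+qz^2$ is a primitive solution with $y$
even, then for a suitable sign
$$
   K_{p,q}=\Q\Bigl(\sqrt p,\sqrt q,\sqrt{\pm(x+y\sqrt p)}\Bigr).
$$
The R\'edei symbol $[p,q,r]$ is symmetric, and it equals $1$ exactly when $r$
splits completely in $K_{p,q}$. This field is the cyclic quartic extension of
$\Q(\sqrt{pq})$ unramified at all finite primes. By a theorem of Scholz
\cite{Sch35}, it is real if and only if $(p/q)_4=(q/p)_4$.

\begin{proof}[Proof of Corollary~\ref{cor:four}]
The hypothesis says that the tuple is almost unlinked, and all $c(i)$ vanish.
So \eqref{eq:law} reads
$$
   \mu(1234)+\mu(2341)=c(12)\,c(34).
$$
For $i\neq j$, the representation $\theta$ attached to the word $ij$ kills
all relations \eqref{eq:koch}. It is onto the dihedral group of order $8$,
and it cuts out $K_{p_i,p_j}$. It maps $\sigma_\infty$ to the central element
with entry $c(ij)$. Hence $c(ij)=1$ exactly when $\{p_i,p_j\}$ is imaginary.
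This proves the first assertion.

Now consider $5,61,149,1669$. The last three primes are $\pm1$ modulo $5$.
Moreover $1669\equiv12^2\pmod{61}$, while $61\equiv43^2$ and
$1669\equiv46^2\pmod{149}$. So all Legendre symbols are $1$. The following
table shows that the four R\'edei symbols are $1$.
$$
\begin{array}{c|c|c|c}
 (p,q,r)&(x,y,z)&\sqrt p\bmod r&x+y\sqrt p\bmod r\\ \hline
 (5,149,61)&(13,2,1)&26&2^2\\
 (5,1669,61)&(43,6,1)&26&4^2\\
 (5,1669,149)&(43,6,1)&68&2^2\\
 (1669,61,149)&(85,2,3)&46&37^2
\end{array}
$$
The pair $\{5,61\}$ is imaginary because $61\equiv1\pmod5$ and
$5^{15}\equiv-1\pmod{61}$. The pair $\{149,1669\}$ is imaginary because
$1669^{37}\equiv1\pmod{149}$ and $149^{417}\equiv-1\pmod{1669}$.
\end{proof}

\begin{rem}
Amano's explicit construction of the symbol assumes that the first prime is
congruent to $5$ modulo $8$ and that its quadratic field has class number
one. Both $5$ and $61$ have these properties.
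\end{rem}

\section{Chebotarev's theorem on average}\label{sec:cheb}

We will need Chebotarev's theorem for primes up to $X$ in fields whose
discriminants are powers of $X$. In this section we show that it holds if a
very small set of ramified primes is excluded. The method, a large sieve
applied to a power of the character sum, goes back to Linnik; see
\cite{DK00}, and \cite{TZ19,LOS24} for much more general statements. We
include the short proof of the case needed here.

\begin{prop}\label{prop:cheb}
Fix integers $D,n$ and a number $\eta>0$. For all large $X$ there is a set
$\EE$ of $(\log X)^{O(1)}$ primes with the following property. Let $L/\Q$ be
Galois with supersolvable group of order at most $D$. Suppose that, apart
from $\ell$, at most $n$ primes ramify in $L$, all of them at most $X$ and
outside $\EE$. Then every class function $\Phi$ on $\Gal(L/\Q)$ with
$|\Phi|\leq1$ and mean value $\ol\Phi$ satisfies
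$$
   \Bigl|\sum_{q\leq X}\Phi(\Frob_q)-\ol\Phi\,\pi(X)\Bigr|\leq\eta\,\pi(X),
$$
where $q$ runs over the primes unramified in $L$.
\end{prop}

\begin{proof}
Implied constants may depend on $\ell,D,n,\eta$. Consider the nontrivial
irreducible characters $\chi$ of $G_\Q$ which factor through a field $L$ as
in the statement, with no condition on $\EE$. Put $a_\chi(q)=\chi(\Frob_q)$
if $\chi$ is unramified at $q$, and $a_\chi(q)=0$ otherwise. Extend $a_\chi$
to a multiplicative function supported on squarefree integers. Call $\chi$
\emph{exceptional} if
$$
   \Bigl|\sum_{q\leq X}a_\chi(q)\Bigr|>\frac{\eta}{2D}\,\pi(X).
$$
We claim that the number $J$ of exceptional characters is $(\log X)^{O(1)}$.

This suffices. By Hermite's theorem only finitely many $\chi$ are unramified
outside $\ell$, and by Chebotarev's theorem none of these is exceptional for
large $X$. Let $\EE$ be the set of primes other than $\ell$ at which some
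exceptional character ramifies, so that $|\EE|\leq nJ$. A field $L$ as in the
statement then has no exceptional character. The estimate follows by
expanding $\Phi$ in at most $D$ irreducible characters, with coefficients of
modulus at most $1$.

To prove the claim, take $\chi\neq\chi'$. The product $\chi\ol\chi'$ is a sum
of nontrivial irreducible characters of a supersolvable group of order at
most $D^2$. Such groups are monomial \cite[\S8.5]{Se77}. So
$L(s,\chi\ol\chi')$ is a product of at most $D^2$ entire Hecke
$L$-functions. Their conductors are $X^{O(1)}$, because the degrees and the
number of ramified primes are bounded. The convexity bound
\cite[Chapter 5]{IK04} gives an integer $A=A(D,n)$ with
$$
   L(s,\chi\ol\chi')\ll\bigl(X(2+|s|)\bigr)^A\qquad
   \text{for }\operatorname{Re}s\geq3/4.
$$
The series $\sum a_\chi(m)\ol{a_{\chi'}(m)}m^{-s}$ is this $L$-function times
an Euler product which is holomorphic and uniformly bounded for
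$\operatorname{Re}s\geq3/4$. Mellin inversion now yields, for $Y\geq2$,
\begin{equation}\label{eq:corr}
   \sum_ma_\chi(m)\ol{a_{\chi'}(m)}\,e^{-m/Y}\ll
   \begin{cases}Y^{3/4}X^A&\text{if }\chi\neq\chi',\\
   Y(\log Y)^D&\text{if }\chi=\chi'.\end{cases}
\end{equation}
The second case is just a divisor bound, since $|a_\chi(q)|^2\leq D$.

Put $k=4A+4$ and $Y=X^k$. Let $\mathcal M\subset[1,Y]$ be the set of products
of $k$ distinct primes up to $X$. We have
$$
   \Bigl(\sum_{q\leq X}a_\chi(q)\Bigr)^k
   =k!\sum_{m\in\mathcal M}a_\chi(m)+O\bigl(\pi(X)^{k-1}\bigr).
$$
So for each exceptional $\chi$ there is $\zeta_\chi$ of modulus one with
$\zeta_\chi\sum_{m\in\mathcal M}a_\chi(m)\gg Y(\log X)^{-k}$. We sum over the
exceptional $\chi$, and apply the Cauchy--Schwarz inequality and
\eqref{eq:corr}:
$$
   \frac{J^2Y^2}{(\log X)^{2k}}
   \ll Y\sum_me^{-m/Y}\Bigl|\sum_\chi\zeta_\chi a_\chi(m)\Bigr|^2
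   \ll JY^2(\log X)^D+\frac{J^2Y^2}{X}.
$$
For large $X$ this gives $J\ll(\log X)^{2k+D}$.
\end{proof}

\section{Equidistribution}\label{sec:equi}

In this section we prove Theorem~\ref{thm:equi}. The first assertion follows
at once from Lemma~\ref{lem:hilbert}, because $\wt g_i^{\,4}=1$ and
$p_i\equiv1\pmod4$ when $\ell=2$. We prove the second by induction on $n$,
the case $n=0$ being trivial.

\medskip
{\bf Removing the last generator. }
Let $\pi$ be the endomorphism of $\Gamma$ which kills $g_n$ and fixes the
other generators. Its kernel is $M:=N_n$, and its image
$\Gamma':=\la g_1,\dots,g_{n-1}\ra$ is reduced. So $\Gamma=M\rtimes\Gamma'$,
where $M$ is an $\F_\ell[\Gamma']$-module generated by $g_n$. For $i<n$ put
$$
   N_i':=\pi(N_i),\qquad M_i:=N_i\cap M,\qquad\text{so that}\quad
   N_i=M_i\rtimes N_i'.
$$
We view $h_n$ as an element of $\Gamma'$ fixing $g_n$. Applying $\pi$ to
$h_1,\dots,h_{n-1},\gamma$ gives a datum $d'$ in $\Gamma'$. It is admissible
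if $d$ is, because $\pi^*B(\Gamma')\subset B(\Gamma)$.

Composing the endomorphisms of Definition~\ref{def:reduced} gives
homomorphisms $\chi_i:\Gamma\to\Z/\ell$ dual to the generators. For $\ell=2$,
the class $\chi_i^2$ is the pullback of $\Z/4\to\Z/2$. It lies in
$B(\Gamma)$, and for this class \eqref{eq:adm} says that $\chi_i(\gamma)=0$.

Put $M^\vee:=\Hom(M,\mu_\ell)$. For $\ell=2$ and
$\psi\in H^1(\Gamma',M^\vee)$, let $E_\psi\in H^2(\Gamma,\{\pm1\})$ be the cup
product of the cocycle $\Gamma\to M$, $ma\mapsto m$, with $\pi^*\psi$. Let
$B_0$ be the group of those $\psi$ for which, in $E_\psi$, a lift of $g_i$
commutes with the preimage of $M_i$ for every $i<n$.

\begin{lem}\label{lem:B}
Let $\ell=2$.
\begin{enumerate}[\rm(1)]
\item $E_\psi\in B(\Gamma)$ if and only if $\psi\in B_0$.
\item In $E_\psi$ we have $[\wt g_n,\wt h_n]=\psi(h_n)(g_n)$, where
$h_n\in\Gamma'$.
\item $|B(\Gamma)|=2\,|B_0|\,|B(\Gamma')|$.
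\end{enumerate}
\end{lem}

\begin{proof}
The class $E_\psi$ is given by the cocycle
$(ma,m'b)\mapsto(a\psi(b))(m)$. This is trivial on $M\times M$ and on
$\Gamma'\times\Gamma'$. The preimage of $N_i$ is abelian exactly when
$\wt g_i$ centralizes it, and $N_i=M_iN_i'$. This proves (1). The cocycle
takes the values $\psi(h_n)(g_n)$ at $(g_n,h_n)$ and $1$ at $(h_n,g_n)$,
which proves (2).

A class in $B(\Gamma)$ restricts to an abelian extension of $M$. This
extension is classified by its squaring map, a $\Gamma'$-invariant character
of $M$. As $g_n$ generates $M$, the only nontrivial such character is
$\chi_n$, and it is attained by $\chi_n^2$. So the classes in $B(\Gamma)$
which are trivial on $M$ form a subgroup of index two.

By the Hochschild--Serre spectral sequence of the split extension
$\Gamma\to\Gamma'$, every class trivial on $M$ is uniquely of the form
$\pi^*E'+E_\psi$, with $E'\in H^2(\Gamma',\{\pm1\})$ and
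$\psi\in H^1(\Gamma',M^\vee)$. Its restriction to $\Gamma'$ is $E'$. Hence it
lies in $B(\Gamma)$ exactly when $E'\in B(\Gamma')$ and $\psi\in B_0$. This
proves (3).
\end{proof}

Put $b:=|B_0|$ if $\ell=2$, and $b:=1$ otherwise. By the lemma,
\begin{equation}\label{eq:ratio}
   \frac{\kappa(\Gamma)}{\kappa(\Gamma')}
   =\frac b{|\Gamma'|}\prod_{i<n}\frac{|M_i|}{|M|}.
\end{equation}

{\bf Poisson summation. }
Let $M$ be any finite $\F_\ell[G_\Q]$-module. Let $\Sigma$ be a finite set of
places containing $\ell$, $\infty$ and the primes where $M$ ramifies, and let
$\Pi_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified
outside $\Sigma$. We write
$\la\varphi,\psi\ra_v=\exp(2\pi\sqrt{-1}\,\mathrm{inv}_v(\varphi\cup\psi))$
for the local Tate pairing. For a function $W_v$ on $H^1(\Q_v,M)$ put
$$
   \wh W_v(\psi):=\frac1{|M|}\sum_{\varphi\in Z^1(\Q_v,M)}
   W_v(\varphi)\,\la\varphi,\psi\ra_v.
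$$
We use the following formula of Alberts and O'Dorney \cite{AO21}, written
here for cocycles:
\begin{equation}\label{eq:poisson}
   \sum_{\varphi\in Z^1(\Pi_\Sigma,M)}\ \prod_{v\in\Sigma}W_v(\varphi)
   =\frac{|M|}{|H^0(\Q,M^\vee)|}
   \sum_{\psi\in H^1(\Pi_\Sigma,M^\vee)}\ \prod_{v\in\Sigma}\wh W_v(\psi).
\end{equation}
Indeed, by Poitou--Tate duality the images of $H^1(\Pi_\Sigma,M)$ and
$H^1(\Pi_\Sigma,M^\vee)$ in the products of the local groups are exact
annihilators of each other. So Fourier analysis on a finite group gives
\eqref{eq:poisson} up to a constant independent of the $W_v$. For
$W_v\equiv1$ it is the Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW08}.

\medskip
{\bf Local weights. }
For a homomorphism $f:D_{p_i}\to\Gamma$, let $w_{p_i}(f)$ be the probability,
for random $(\tau,\sigma)\in T_{p_i}$ and uniformly random $u\in\Gamma$, that
\begin{equation}\label{eq:compatible}
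   uf(\tau)u^{-1}=g_i,\qquad uf(\sigma)u^{-1}\in h_i.
\end{equation}
Similarly, let $w_\infty(f)$ be the probability that
$uf(\sigma_\infty)u^{-1}=\gamma$. Then
\begin{equation}\label{eq:weights}
   P_S(d)=\sum_{\rho:G_S\to\Gamma}w(\rho),\qquad
   w(\rho):=\prod_{v\in S\cup\{\infty\}}w_v(\rho|_{D_v}).
\end{equation}
To see this, note that at most one $\rho$ fits a given marking, since the
$\tau_i$ generate $G_S$. Only surjective $\rho$ contribute to either side,
because a subgroup of the $\ell$-group $\Gamma$ containing a conjugate of
each $g_i$ is all of $\Gamma$. For surjective $\rho$, a random element of
$G_\Q$ has uniformly distributed image. We write $w_v'$ and $w'$ for the
weights attached to $d'$.

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
Let $d$ be admissible and write $S=(S',q)$. If $w(\rho)\neq0$, then
$\rho':=\pi\rho$ is unramified at $q$ and $w'(\rho')\neq0$. So we fix $S'$ and
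a homomorphism $\rho':G_{S'}\to\Gamma'$ with $w'(\rho')\neq0$, and study
$$
   Q(q):=\sum_{\pi\rho=\rho'}w(\rho)
$$
as a function of $q$. Let $G_\Q$ act on $M$ through the surjection $\rho'$,
and put $\Sigma:=S'\cup\{\ell,\infty\}$. The lifts $\rho=\varphi\rho'$ of
$\rho'$ correspond to cocycles $\varphi$ with values in $M$.

We apply \eqref{eq:poisson} to the set $\Sigma\cup\{q\}$. We take
$W_v(\varphi)=w_v(\varphi\rho')$ for $v\neq\ell$, and for $W_\ell$ the
indicator function of the unramified classes. These functions depend only on
the class of $\varphi$, since conjugation by $M$ adds a coboundary. For the
same reason we may restrict $u$ to $\Gamma'$ when computing $\wh W_v$.

Let $k:=\Q(\mu_\ell)$ if $\ell$ is odd and $k:=\Q(\sqrt{-1})$ if $\ell=2$, so
that $\PP$ is the set of primes which split completely in $k$. Let $K$ be the
field cut out by $\rho'$. It is unramified at $\ell$, so
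$\Gal(Kk/\Q)=\Gamma'\times\Gal(k/\Q)$.

\smallskip
\emph{{\bf Claim 1. }We have $|\wh W_\ell|\leq1$ and $\wh W_\ell(0)=1$. For
$i<n$,
$$
   \wh W_{p_i}(\psi)=w'_{p_i}(\rho')\frac{|M_i|}{|M|}A_{p_i}(\psi),\qquad
   \wh W_\infty(\psi)=w'_\infty(\rho')\frac1{|M|}A_\infty(\psi),
$$
where $|A_v|\leq1$ and $A_v(0)=1$. If $\ell=2$ and
$\psi\in H^1(\Gamma',M^\vee)$, then $\wh W_2(\psi)=1$ and
$$
   A_\infty(\psi)\prod_{i<n}A_{p_i}(\psi)=
   \begin{cases}\psi(h_n)(g_n)&\text{if }\psi\in B_0,\\
   0&\text{otherwise.}\end{cases}
$$}

There are $|M|$ unramified cocycles at $\ell$, which gives the first
statement. Fix $(\tau,\sigma)\in T_{p_i}$ and $u\in\Gamma'$ such that $\rho'$
satisfies the analogue of \eqref{eq:compatible} for $d'$. Exactly $|M_i|$
elements $h\in h_i$ lie over $u\rho'(\sigma)u^{-1}$, and they form a coset of
$M_i$. Each commutes with $g_i$, and $g_i^{p_i-1}=1$. By \eqref{eq:local},
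each therefore defines one local lift $f=\varphi\rho'$ satisfying
\eqref{eq:compatible}. This gives the formula for $\wh W_{p_i}$, with
$A_{p_i}(\psi)$ the average of $\la\varphi,\psi\ra_{p_i}$ over these choices.
At $\infty$ there is one such lift for each suitable $u$.

Now let $\ell=2$ and $\psi\in H^1(\Gamma',M^\vee)$. Then
$\la\varphi,\psi\ra_v=f^*E_\psi$. By Lemma~\ref{lem:hilbert}, this equals $1$
at $2$, equals $\wt\gamma^{\,2}$ at $\infty$, and equals $[\wt g_i,\wt h]$ at
$p_i$. The last expression is a character in $h$ on the centralizer of $g_i$.
If $\psi\notin B_0$, it is nontrivial on $M_i$ for some $i$, and its average
over each coset of $M_i$ vanishes. If $\psi\in B_0$, then
$E_\psi\in B(\Gamma)$. By \eqref{eq:adm} and Lemma~\ref{lem:B}, the product
in question is then $[\wt g_n,\wt h_n]=\psi(h_n)(g_n)$. This proves Claim 1.

\smallskip
Define $e:\mu_\ell\to\mathbb R$ by $e(1)=1$ and $e(\zeta)=-1/(\ell-1)$ for
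$\zeta\neq1$. For $\psi\in H^1(\Pi_\Sigma,M^\vee)$ and $s\in G_\Q$ put
$$
   \Phi^0_\psi(s):=\begin{cases}e\bigl(\psi(s)(g_n)\bigr)&
   \text{if }s\in G_k\text{ and }\rho'(s)=h_n,\\0&\text{otherwise.}\end{cases}
$$
This depends only on the class of $\psi$, since $h_n$ fixes $g_n$. Let
$\Phi_\psi$ be the class function obtained by averaging $\Phi^0_\psi$ over
conjugates.

\smallskip
\emph{{\bf Claim 2. }If $\psi$ is ramified at $q$, then $\wh W_q(\psi)=0$.
Otherwise $\wh W_q(\psi)=\Phi_\psi(\Frob_q)$.}
\smallskip

Fix $(\tau,\sigma)\in T_q$ and $u\in\Gamma'$ with
$u\rho'(\sigma)u^{-1}=h_n$. Then $m:=u^{-1}g_nu\in M$ is fixed by $D_q$. The
lifts satisfying \eqref{eq:compatible} are the cocycles with
$\varphi(\tau)=m$. They form a coset of the group of unramified cocycles,
which has order $|M|$. The unramified classes for $M$ and for $M^\vee$ are
exact annihilators, so the sum of $\la\varphi,\psi\ra_q$ over this coset
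vanishes unless $\psi$ is unramified.

If $\psi$ is unramified, the pairing is constant on the coset. We may compute
it with $\varphi=\chi m$, where $\chi:D_q\to\Z/\ell$ is a character with
$\chi(\tau)=1$. It is then the norm residue symbol of the ramified character
$\chi$ and the unramified Kummer class $s\mapsto\psi(s)(m)$. This symbol is
$1$ if $\psi(\sigma)(m)=1$. Otherwise it runs uniformly through the
nontrivial $\ell$-th roots of unity as $\tau$ varies. So its average over
$\tau$ is $e(\psi(\sigma)(m))$. If $u=\rho'(t)$, this equals
$\Phi^0_\psi(t\sigma t^{-1})$. Averaging over $t\in G_\Q$ proves Claim 2.

\smallskip
By \eqref{eq:poisson} and Claim 2 we have $Q(q)=\Phi(\Frob_q)$, where
\begin{equation}\label{eq:Phi}
   \Phi:=\sum_{\psi\in H^1(\Pi_\Sigma,M^\vee)}a(\psi)\,\Phi_\psi,\qquad
   a(\psi):=\frac{|M|}{|H^0(\Q,M^\vee)|}\prod_{v\in\Sigma}\wh W_v(\psi).
\end{equation}
The coefficients $a(\psi)$ do not depend on $q$, and $|a(\psi)|\leq1$ by
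Claim 1.

\smallskip
\emph{{\bf Claim 3. }The mean value of $\Phi$ on $G_k$ is
$w'(\rho')\,\kappa(\Gamma)/\kappa(\Gamma')$.}
\smallskip

The function $\Phi^0_\psi$ is supported on one coset $s_0G_{Kk}$, which has
measure $1/|\Gamma'|$ in $G_k$. For $t\in G_{Kk}$ we have
$$
   \psi(s_0t)(g_n)=\psi(s_0)(g_n)\cdot\psi(t)(g_n).
$$
The restriction of $\psi$ to $G_{Kk}$ is a homomorphism whose image is a
$G_\Q$-submodule of $M^\vee$. Since $g_n$ generates $M$, this image
annihilates $g_n$ only if it is zero. The function $e$ has mean zero on
$\mu_\ell$. Hence $\Phi_\psi$ has mean zero on $G_k$ unless $\psi$ is
inflated from
$$
   H^1\bigl(\Gamma'\times\Gal(k/\Q),\,M^\vee\bigr).
$$

Suppose that $\ell$ is odd. Then $\Gal(k/\Q)$ has order prime to $\ell$ and
acts on $M^\vee$ through a nontrivial character. So this cohomology group and
$H^0(\Q,M^\vee)$ both vanish. Only $\psi=0$ contributes, and Claim 3 follows
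from Claim 1 and \eqref{eq:ratio}.

Suppose that $\ell=2$. Then $H^0(\Q,M^\vee)$ has order two and is generated
by $\chi_n$. The group displayed above is
$H^1(\Gamma',M^\vee)\oplus\la\omega\ra$, where $\omega$ is the product of
$\chi_n$ with the quadratic character $\varepsilon$ of $k$.

Adding $\omega$ to $\psi$ changes neither $\Phi_\psi$ nor $a(\psi)$. Indeed,
$\varepsilon$ vanishes on $G_k$ and on each $D_{p_i}$, and
$\varphi\cup\omega=(\chi_n\circ f)\cup\varepsilon$ for $f=\varphi\rho'$. For
the lifts $f$ which occur, this class is trivial at $\infty$ because
$\chi_n(\gamma)=0$. It is trivial at $2$ because $f$ is unramified and $-1$
is a unit. The resulting factor $2$ cancels $|H^0(\Q,M^\vee)|$.

Finally, for $\psi\in H^1(\Gamma',M^\vee)$ the mean of $\Phi_\psi$ on $G_k$
is $\psi(h_n)(g_n)/|\Gamma'|$. By Claim 1, each $\psi\in B_0$ therefore
contributes
$$
   \frac{w'(\rho')}{|\Gamma'|}\prod_{i<n}\frac{|M_i|}{|M|},
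$$
and the other classes contribute $0$. With \eqref{eq:ratio}, this proves
Claim 3.

\smallskip
It remains to average over $q$ and $S'$. There are at most $|\Gamma'|^{n-1}$
choices of $\rho'$. The module $M^\vee$ has a filtration with quotients
$\mu_\ell$, and $H^1(\Pi_\Sigma,\mu_\ell)$ is the group of $\Sigma$-units
modulo $\ell$-th powers. So the number of terms in \eqref{eq:Phi} is bounded
in terms of $\Gamma$ alone.

Each $\Phi_\psi$ factors through the Galois group of a field unramified
outside $\Sigma$. This group embeds in
$$
   M^\vee\rtimes\bigl(\Gamma'\times\Gal(k/\Q)\bigr),
$$
which has bounded order. It is supersolvable, because the second factor is
nilpotent and $M^\vee$ has an invariant filtration with cyclic quotients.

Fix $\eta>0$ and take $\EE$ from Proposition~\ref{prop:cheb}. Suppose that
the primes in $S'$ are at most $X$ and lie outside $\EE$. We apply the
proposition to each $\Phi_\psi$ and sum over $\rho'$, using
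\eqref{eq:weights} and Claim 3. Thus the average of $P_{(S',q)}(d)$ over
$q\in\PP\setminus S'$ with $q\leq X$ is
$$
   P_{S'}(d')\,\frac{\kappa(\Gamma)}{\kappa(\Gamma')}+O(\eta),
$$
with a constant depending only on $\Gamma$. The tuples $S'$ which meet $\EE$
form a proportion $o(1)$ of all tuples, and $0\leq P_S\leq1$. By induction
the average of $P_{S'}(d')$ tends to $\kappa(\Gamma')$. Since $\eta$ is
arbitrary, the theorem follows.
\end{proof}

\section{Almost unlinked primes}\label{sec:brunnian}

In this section we deduce Theorem~\ref{thm:brunnian} by making the admissible
data explicit for one particular group.

\medskip
{\bf The reduced free group. }
For a set $A$ of $a\geq1$ letters, let $\Lambda_A$ be the quotient of
$\F_\ell\la X_i:i\in A\ra$ by all monomials with a repeated letter. Let
$\Gamma_A\subset\Lambda_A^\times$ be the group generated by the elements
$x_i=1+X_i$. Let $Z_A$ be the central subgroup of those $1+w\in\Gamma_A$ for
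which $w$ is homogeneous of degree $a$. Put
$$
   d_a:=\sum_{s=1}^a\binom as(s-1)!\,.
$$
The next lemma is the version modulo $\ell$ of results of Milnor \cite{Mi54}.

\begin{lem}\label{lem:milnor}
Fix $j\in A$.
\begin{enumerate}[\rm(1)]
\item The group $\Gamma_A$ is reduced, of order $\ell^{d_a}$.
\item The coefficients of the $(a-1)!$ orderings of $A$ which end in $j$ give
an isomorphism $Z_A\cong\F_\ell^{(a-1)!}$. If $a\geq2$, then
$(z_i)\mapsto\prod_{i\neq j}[x_i,z_i]$ is an isomorphism
$\prod_{i\neq j}Z_{A\setminus i}\to Z_A$.
\item Let $H$ be generated by elements $u_i$, $i\in A$, which satisfy
$u_i^\ell=1$ and have abelian normal closures. Then $x_i\mapsto u_i$ defines
a homomorphism $\Gamma_A\to H$.
\end{enumerate}
\end{lem}

\begin{proof}
The ideal generated by $X_j$ has square zero, and conjugation by $x_i$ acts
on it as $1+\ad X_i$. So the normal closure of $x_j$ is abelian. It consists
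of the $1+w$ with $w$ in the span of the elements
$$
   \ad(X_{i_1})\cdots\ad(X_{i_s})X_j,\qquad
   i_1,\dots,i_s\in A\setminus j\ \text{ distinct}.
$$
These are linearly independent, because the only monomial ending in $X_j$ in
such an element is $X_{i_1}\cdots X_{i_s}X_j$. Their number is
$d_a-d_{a-1}$. The substitution $X_j\mapsto0$ is a retraction of $\Gamma_A$
onto $\Gamma_{A\setminus j}$. Its kernel is the normal closure of $x_j$, and
contains $Z_A$. This proves (1) and (2).

For (3), let $H_i$ be the normal closure of $u_i$. The operator $T_i=u_i-1$
maps the $\F_\ell[H]$-module $H_j$ into the submodule $H_i\cap H_j$, on which
$T_i$ vanishes. Hence $H_j$ is spanned by the elements
$T_{i_1}\cdots T_{i_s}u_j$ with distinct indices different from $j$. By
induction $|H|\leq\ell^{d_a}$. The same bound applies to the subgroup of
$\Gamma_A\times H$ generated by the pairs $(x_i,u_i)$. This subgroup surjects
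onto $\Gamma_A$, so it is the graph of a homomorphism.
\end{proof}

From now on $A=\{1,\dots,n\}$ with $n\geq2$, and
$$
   \Gamma:=\Gamma_A/Z_A,\qquad g_i:=x_i.
$$
This group is reduced, and $\Gamma/N_i=\Gamma_{A\setminus i}$. An element
$h\in\Gamma_{A\setminus i}$ commutes with $x_i$ in $\Gamma$ exactly when
$X_ih-hX_i$ is homogeneous of degree $n$, that is, when
$h\in Z_{A\setminus i}$.

\begin{lem}\label{lem:unlinked}
A marked tuple $S$ is almost unlinked if and only if there is a homomorphism
$\rho:G_S\to\Gamma$ with $\rho(\tau_i)=x_i$ for all $i$. In this case, for an
ordering $Ji$ of $A$, the number $\mu(Ji)$ is the coefficient of $J$ in the
image of $\rho(\sigma_i)$ in $Z_{A\setminus i}$. For $\ell=2$, neither the
condition nor these numbers depend on the marking.
\end{lem}

\begin{proof}
By \eqref{eq:koch}, $\rho$ exists exactly when each $y_i$ commutes with $x_i$
in $\Gamma$. This means that the image of $y_i$ in $\Gamma_{A\setminus i}$
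lies in $Z_{A\setminus i}$, which gives the first two statements.

Let $\ell=2$, and consider another marking $(\tau_i',\sigma_i')$. Then
$\rho(\tau_i')$ is the image of $u_ix_iu_i^{-1}$ for some $u_i\in\Gamma_A$.
The substitution $X_i\mapsto u_iX_iu_i^{-1}$ defines an automorphism $\alpha$
of $\Lambda_A$ which is the identity on the associated graded ring. It
preserves $\Gamma_A$, $Z_A$ and each ideal $(X_i)$, and it induces the
identity on $Z_{A\setminus i}$. So $\alpha^{-1}\rho$ is the homomorphism
belonging to the new marking. Modulo $N_i$, the element $\rho(\sigma_i')$ is
conjugate to the central element $\rho(\sigma_i)$, so the two agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brunnian}]
We first compute $B(\Gamma)$. Adding $\chi_i^2$ to a class changes the square
of a lift of $x_i$ and no other such square. So $B(\Gamma)$ is the direct sum
of the span of the $\chi_i^2$ and the group $B_1$ of classes in which all
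$\wt x_i$ have order two.

By Lemma~\ref{lem:milnor}(3), each class in $B_1$ is the pushout of
$\Gamma_A\to\Gamma$ along a character of $Z_A$. Conversely, all such pushouts
lie in $B_1$. They are pairwise distinct, because
$Z_A\subset[\Gamma_A,\Gamma_A]$. Therefore
$$
   |B(\Gamma)|=2^{\,n+(n-1)!},\qquad\kappa(\Gamma)=2^{\,(n-1)!-nd_{n-1}}.
$$
Moreover, the admissible data are the tuples with $h_i\in Z_{A\setminus i}$,
$\gamma\in[\Gamma,\Gamma]$ and $\gamma^2=1$ which satisfy
\begin{equation}\label{eq:top}
   \wt\gamma^{\,2}\prod_{i=1}^n[x_i,h_i]=1\qquad\text{in }Z_A,
\end{equation}
where $\wt\gamma\in\Gamma_A$ lifts $\gamma$.

By Lemma~\ref{lem:milnor}(2), the elements $h_n$ and $\gamma$ can be chosen
freely, and they determine $h_1,\dots,h_{n-1}$. The basic symbols are
coordinates for $h_n$. So Theorem~\ref{thm:equi} and Lemma~\ref{lem:unlinked}
prove (a), with
\begin{equation}\label{eq:delta}
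   \delta_n=t_n\,2^{\,(n-1)!-nd_{n-1}},\qquad
   t_n:=\#\{\gamma\in[\Gamma,\Gamma]:\gamma^2=1\}.
\end{equation}

Let us evaluate this for small $n$. We have $d_2=3$, $d_3=8$, $d_4=24$ and
$d_5=89$, and $[\Gamma,\Gamma]$ has order $2^{\,d_n-(n-1)!-n}$. For $n\geq3$
and $\gamma\in[\Gamma,\Gamma]$ write $\wt\gamma=1+C$, so that
$\wt\gamma^{\,2}=1+C^2$. The series $C$ begins with
$\sum_{i<j}c_{ij}[X_i,X_j]$, and $\gamma\mapsto(c_{ij})$ is a homomorphism
onto $\F_2^{\binom n2}$.

For $n\leq4$ the condition $\gamma^2=1$ is automatic, so $t_3=2^3$ and
$t_4=2^{14}$. For $n=5$ it says that the graph with edges $\{i,j\}$,
$c_{ij}=1$, has no two disjoint edges. There are $76$ such graphs: the empty
graph, $10$ single edges, $55$ larger stars and $10$ triangles. So
$t_5=76\cdot2^{50}$. This gives the stated values of $\delta_n$.

For (b), the coefficient of an ordering $I$ in \eqref{eq:top} says that
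$\mu(I)+\mu(I^+)=C^2(I)$. By Theorem~\ref{thm:equi}, all $t_n$ values of
$\gamma$ are equally likely. For $n\geq4$ take
$$
   \wt\gamma=(1+C_1)(1+C_2),\qquad C_1=[X_1,X_2],\qquad
   C_2=\ad(X_3)\cdots\ad(X_{n-1})X_n.
$$
Then $C^2=C_1C_2+C_2C_1$ is homogeneous of degree $n$, and its coefficient at
$12\cdots n$ is $1$. So cyclic symmetry fails with positive probability.

For $n=4$ the six numbers $c_{ij}$ are independent and uniform. The defect at
the word $1234$ is $c_{12}c_{34}$, which equals $1$ with probability $1/4$.
All defects vanish exactly when $c_{12}c_{34}=c_{13}c_{24}=c_{14}c_{23}=0$,
and this has probability $(3/4)^3$.
\end{proof}

\begin{rem}
For odd $\ell$, every tuple $(h_i)\in\prod_iZ_{A\setminus i}$ is admissible.
By Theorem~\ref{thm:equi}, each occurs with probability $\ell^{-nd_{n-1}}$
for a random marked $n$-tuple of primes. So an almost unlinked $n$-tuple then
has $n\,(n-2)!$ independent uniformly distributed symbols, and there is no
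reciprocity law among them.
\end{rem}

\end{document}
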